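# Channel Capacity and the Exact Learning Curve of Deep Neural Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider learning a fully connected network with $L\ge2$ hidden layers, all of width proportional to the input dimension $d$, from $n\approx\alpha d^2$ noisy evaluations at Gaussian inputs. The Bayes-optimal performance in this regime has been predicted by the non-rigorous replica method. We determine the limiting mutual information and the optimal prediction error at every depth, for symmetric i.i.d. weights and smooth activations with no Hermite component of degree at most two. Below an explicit threshold, the samples carry information at the capacity of the additive white Gaussian noise (AWGN) channel, and yet no predictor asymptotically beats the zero function. At the threshold the error drops discontinuously. As the depth grows the transition becomes all-or-nothing. For discrete weights it then occurs where the entropy of the weights per sample equals the capacity. For Gaussian weights it requires a number of samples quadratic in the depth.

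## 1 Introduction

A fully connected network with weights $\theta=(W^1,\dots,W^L)$ maps an input $x^0=x\in\mathbb R^d$ to a number $F_\theta(x)$ by

$$u^l=\frac{W^lx^{l-1}}{\sqrt{k_{l-1}}},\qquad x^l=\sigma(u^l)\in\mathbb R^{k_l},\qquad F_\theta(x)=\frac{a\cdot x^L}{\sqrt{k_L}}.\tag{1}$$

In the teacher–student problem, $\theta$ is drawn at random. A learner who knows its distribution observes a set $D_n$ of $n$ independent samples

$$x_m\sim\mathcal N(0,I_d),\qquad y_m=F_\theta(x_m)+\mathcal N(0,\Delta).$$

We take all widths proportional to $d$, so that there are $\Theta(d^2)$ weights, and ask: *how many samples are needed before the network can be predicted at all, and how small can the error then be made?*

With $n=\Theta(d)$ samples, the network is information-theoretically equivalent to a noisy linear model [7, 9]. The nonlinear structure becomes learnable at $n=\Theta(d^2)$. For that regime, Barbier, Camilli, Nguyen, Pastore and Skerk [4] derived a formula by the replica method. To our knowledge, no such formula has been proved for a network with two or more nonlinear hidden layers. We prove it here for every depth.

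Our starting point is an idea that Romanov, Bendory and Ordentlich [23] used for Gaussian mixtures. They view the unknown object as a channel code, compare the information in one sample with the AWGN capacity, and pass between information and estimation error by the I-MMSE relation. In our problem the functions $F_\theta$ form a codebook, and each sample is one use of an AWGN channel. We show that this code is efficient throughout learning: away from phase transitions, a new sample carries exactly the capacity corresponding to the current prediction error. This gives a differential equation for the mutual information. Most of our work goes into finding its initial condition.

### 1.1 Formal Problem Formulation

The depth $L\ge2$ and the noise variance $\Delta>0$ are fixed, and $d\to\infty$ with $n/d^2\to\alpha$. We assume the following.

- **Widths.** $k_l=\lceil\gamma_ld\rceil$, with $\gamma_0=1$ and $\gamma_l>0$. We write $w_l=\gamma_{l-1}\gamma_l$.
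- **Weights.** The entries of $\theta$ are i.i.d. from a symmetric law $P$ with unit variance and all moments finite.
- **Readout.** The $a_j$ are known and uniformly bounded. Their empirical law converges to some $\nu$ with $\int a^2d\nu=1$.
- **Activation.** $\sigma$ is $C^4$ with polynomially bounded derivatives, and $\sigma=\sum_{p\ge3}\mu_p\mathrm{He}_p/\sqrt{p!}$ with $\sum_p\mu_p^2=1$.

An example of an activation is $\tanh$ with its linear Hermite component removed, suitably rescaled. We study the mutual information $I(\theta;D_n)$ and the Bayes prediction error at a fresh input,

$$\varepsilon_n=\mathbb E\big(F_\theta(x)-\mathbb E[F_\theta(x)\mid D_n,x]\big)^2 .$$

Computational cost is not considered. The letter $Z$ denotes independent standard Gaussian noise of the appropriate dimension. Constants $C,c>0$ do not depend on $d$.

### 1.2 Main Results

The results involve the AWGN capacity at power $t$ and the kernel of the activation,

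$$\mathsf C(t)=\tfrac12\log(1+t/\Delta),\qquad g(t)=\sum_{p\ge3}\mu_p^2t^p .$$

For $W\sim P$ and $q\in[0,1]$, let

$$i(\lambda)=I(W;\sqrt\lambda W+Z),\qquad r(q)=\sup_{\lambda\ge0}\{i(\lambda)-\lambda(1-q)/2\}.$$

For Gaussian weights, $r(q)=-\frac12\log(1-q)-\frac q2$. For finitely supported weights, $r(1)$ is the entropy $H(P)$.

A *profile* $q$ consists of numbers $q_1,\dots,q_{L-1}\in[0,1]$ and a measurable function $q_L(a)\in[0,1]$. It describes how well each layer has been learned. Put $\rho_0=1$ and $\rho_l=g(q_l\rho_{l-1})$ for $l<L$. The *overlap* and the *rate* of the profile are

$$Q(q)=\int a^2g\big(q_L(a)\rho_{L-1}\big)\,d\nu,\qquad R(q)=\sum_{l<L}w_lr(q_l)+w_L\int r(q_L(a))\,d\nu .$$

Define the concave function

$$\mathcal I(\alpha)=\inf_q\big\{R(q)+\alpha\,\mathsf C(1-Q(q))\big\}.\tag{2}$$

Our first result gives the entire learning curve.

**Theorem 1.** *For every $\alpha>0$, $I(\theta;D_n)/d^2\to\mathcal I(\alpha)$. If $\mathcal I$ is differentiable at $\alpha$, which excludes at most countably many values, then*

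$$\varepsilon_n\to1-Q^*(\alpha),\qquad\text{where }\ \mathsf C(1-Q^*(\alpha))=\mathcal I'(\alpha).$$

If $Q$ is a limit of overlaps along a minimizing sequence in (2), then $\mathsf C(1-Q)$ is a supergradient of $\mathcal I$. Thus $Q^*$ is the overlap of the optimal profile.

Our second result locates the onset of learning. Let

$$\alpha_c=\inf_{q:\,Q(q)>0}\ \frac{R(q)}{\mathsf C(1)-\mathsf C(1-Q(q))}.$$

**Theorem 2.** *We have $0<\alpha_c<\infty$. Moreover:*

1. *If $\alpha<\alpha_c$, then $I(\theta;D_n)/n\to\mathsf C(1)$ and $\varepsilon_n\to1$.*
2. *There is $Q_0>0$ such that $\limsup\varepsilon_n\le1-Q_0$ for every $\alpha>\alpha_c$.*

For deep networks the threshold takes the form "rate equals capacity".

**Theorem 3.** *Let all $\gamma_l=1$ and all $a_j=1$. Put $\mathsf R_L=L\,H(P)$ if $P$ is finitely supported, and $\mathsf R_L=\frac{L^2}4\log\mathbb E\sigma'(Z)^2$ if $P$ is Gaussian. Then, as $L\to\infty$,*

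$$\alpha_c=(1+o(1))\,\mathsf R_L/\mathsf C(1).$$

*If $\alpha=\beta\,\mathsf R_L/\mathsf C(1)$ with $\beta>1$ fixed, then $\lim_{L\to\infty}\limsup_{d\to\infty}\varepsilon_n=0$.*

### 1.3 Prior Art

Rigorous Bayes-optimal asymptotics are known for generalized linear models [5] and, under a technical hypothesis, for one hidden layer of bounded width [2]. For widths proportional to $d$, the linear equivalence at $n=\Theta(d)$ was conjectured in [9] and proved in [7]. At $n=\Theta(d^2)$, one hidden layer with quadratic activation and Gaussian weights was solved in [14], with a rigorous treatment in [25].

The closest work is the replica theory of [4]. For arbitrary depth it assumes, as we do, that the Hermite components of degree at most two vanish. After its conjugate variables are eliminated, its potential has the form (2). Nguyen and Barbier [16] use this theory to predict, also non-rigorously, that with two hidden layers learning starts in a single jump.

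Theorem 1 proves the arbitrary-depth prediction for Gaussian label noise, and Theorem 2 proves such a jump under our assumptions. The theory of [4] also treats other output channels and, for at most two hidden layers, broader classes of activations. We do not address those cases. In particular, ReLU and unmodified $\tanh$ are not covered.

Besides [23], we draw on several known ideas.

- Following the information gained from one more sample is the method of [21].
- The Hamilton–Jacobi view of inference is due to Mourrat [15], and joint convexity in the signal-to-noise ratios is exploited in [8].
- Forcing overlaps to concentrate by adding a weak side channel is standard; see [3].
- Gaussian behavior of chaos variables with small contractions is the phenomenon of [17, 18].
- Distinguishing tensor networks by ranks across cuts is familiar from [11].

The main difficulty specific to depth is that the order parameters are matrices of growing size, which interact across layers.

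**Paper outline.** Section 2 collects facts about Gaussian channels. Section 3 represents the network by a tensor code. Sections 4 and 5 give matching bounds on the information carried by that code, and Section 6 returns to samples. The longer proofs are in the appendices.

## 2 Background on Gaussian Channels

We use the matrix form of the I-MMSE relation [10, 22].

**Proposition 4.** *Let $V$ be a bounded random vector. The information $I(V;AV+Z)$ depends on the matrix $A$ only through $S=A^\top A$; call it $J(S)$. On the positive semidefinite cone, $J$ is concave and continuously differentiable, with gradient $\frac12M(S)$. Here $M(S)=\mathbb E\,\mathrm{Cov}(V\mid S^{1/2}V+Z)$, and $M$ is non-increasing in the semidefinite order.*

For jointly distributed vectors $X,Y$, write

$$I(X)=I(X;X+Z),\qquad \mathrm m(X|Y)=\mathbb E\|X-\mathbb E[X\mid Y+Z]\|^2 .$$

The following lemma is proved in Appendix A.

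**Lemma 5.**

(a) *For bounded $X,Y$: $\ I(X)\le I(Y)-\frac12\mathrm m(Y|Y)+\frac12\mathrm m(X|Y)$.*

(b) *Let $V$ have i.i.d. entries from a bounded $P$, and let $\Gamma\succeq0$ have eigenvalues $\lambda_m$. Then $I(\Gamma^{1/2}V)\ge\sum_mi(\lambda_m)$.*

(c) *For $X,Y$ in the same space with finite moments: $\ |I(X)-I(Y)|\le\|X-Y\|_{L^2}(\|X\|_{L^2}+\|Y\|_{L^2})$.*

## 3 The Network as a Channel Code

Call the model *truncated* if $P$ is bounded and $\sigma$ is a polynomial, of degree $M$ say. We work with truncated models until the proof of Theorem 1. Lemma 8 justifies this.

Let $\mathcal H_0=\mathbb R^d$ and $\mathcal H_l=\bigoplus_{p=3}^M\mathcal H_{l-1}^{\otimes p}$. Starting from the coordinate vectors $h^0_i$, define

$$z^l_j=\frac1{\sqrt{k_{l-1}}}\sum_iW^l_{ji}h^{l-1}_i,\qquad h^l_j=\bigoplus_p\mu_p(z^l_j)^{\otimes p},\qquad \Phi(\theta)=\frac1{\sqrt{k_L}}\sum_ja_jh^L_j .$$

We regard $\Phi(\theta)$ as the codeword of $\theta$. Primes will denote quantities computed from a second set of weights $\theta'$. The overlap matrices $B^l_{jj'}=\langle z^l_j,z'^l_{j'}\rangle$ and $K^l_{jj'}=\langle h^l_j,h'^l_{j'}\rangle$ satisfy exactly

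$$K^0=I,\quad B^l=\frac{W^lK^{l-1}(W'^l)^\top}{k_{l-1}},\quad K^l=g[B^l],\quad\langle\Phi,\Phi'\rangle=\frac{a^\top K^La}{k_L},\tag{3}$$

where $g[\cdot]$ acts entrywise. Lemmas 6–8 are proved in Appendix B.

**Lemma 6.** *Let the pairs $(W^l_{ji},W'^l_{ji})$ be independent, with marginals $P$ and correlations $q_{l,j}\in[0,1]$, where $q_{l,j}=q_l$ for $l<L$. With probability at least $1-Ce^{-c\sqrt d}$, all weight matrices have operator norm at most $C\sqrt d$, and*

$$B^l_{jj'}=\mathbf 1_{j=j'}\,q_{l,j}\rho_{l-1}+O(d^{-1/4}),\qquad\langle\Phi,\Phi'\rangle=\frac1{k_L}\sum_ja_j^2g(q_{L,j}\rho_{L-1})+O(d^{-1/4}),$$

*uniformly in $l,j,j'$.*

Let $\mathcal G$ be the set of $\theta$ in the support of the prior for which these conclusions hold with $\theta'=\theta$ and all correlations equal to $1$. On $\mathcal G$ we have $\|\Phi\|^2=1+o(1)$. For $\theta,\theta'\in\mathcal G$, the matrices $B^l$ and $K^l$ have bounded operator norm.

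Let $\bar\theta=\theta$ if $\theta\in\mathcal G$, and otherwise draw $\bar\theta$ afresh from the prior conditioned on $\mathcal G$. Unless stated otherwise, $z$, $h$ and $\Phi$ are evaluated at $\bar\theta$. A *posterior sample* is a copy $(\theta',\bar\theta')$ of $(\theta,\bar\theta)$ that is conditionally independent of it given the observations.

Appendix B.2 associates with $\Phi(\theta)$ a polynomial $\tilde F_\theta(x)$ of bounded degree. The next lemma is uniform over $\mathcal G$, so it applies to posterior samples however they are correlated.

**Lemma 7.** *Uniformly over weights in $\mathcal G$:*

(a) *Every fixed joint moment of $\tilde F_{\theta^1}(x),\dots,\tilde F_{\theta^m}(x)$ is within $O(d^{-1/2})$ of that of a centered Gaussian vector with covariances $\langle\Phi(\theta^b),\Phi(\theta^{b'})\rangle$.*

(b) *The maps $\theta\mapsto d\,\Phi$ and $\theta\mapsto\sqrt d\,(z^l_j)_j$ are $C$-Lipschitz in the Frobenius norm.*

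**Lemma 8.** *Given a general model, clip the weights at $\pm M$, cut the Hermite series of $\sigma$ at degree $M$, and restore both normalizations. Let $\tilde F$ be built from this truncated model. Then*

$$\omega_M:=\limsup_d\|F_\theta(x)-\tilde F_{\bar\theta}(x)\|_{L^2}\to0\qquad(M\to\infty).$$

*Moreover, the function*

$$\mathcal I(\alpha,s)=\inf_q\big\{R(q)+\alpha\mathsf C(1-Q(q))+\tfrac s2(1-Q(q))\big\}$$

*of the truncated model converges pointwise to that of the original model.*

The next two sections compute the information obtained by sending the codeword itself over an AWGN channel.

**Proposition 9.** *For every $s\ge0$, $\ I(\sqrt s\,d\,\Phi)/d^2\to\mathcal I(0,s)$.*

## 4 Proof of Lower Bound

### 4.1 Step I: Concentration of the Overlaps

Call a map $X$ from $\mathcal G$ to a Euclidean space *admissible* if it is $C$-Lipschitz and $\|X\|\le Cd$. Let $\tilde D_n$ consist of $n=O(d^2)$ samples generated from $\tilde F_{\bar\theta}$, and put

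$$\mathbb F(X)=\tfrac12\mathbb E\|X\|^2-I(\bar\theta;\tilde D_n,X+Z).$$

Lemmas 10 and 11 are proved in Appendix C.

**Lemma 10.** *Let $X,Y$ be admissible maps into the same space, and let $\bar\theta'$ be a posterior sample given $(\tilde D_n,X+Z)$. For each $\delta>0$,*

$$\Pr\Big(\big\langle X(\bar\theta'),\,Y(\bar\theta)-X(\bar\theta)\big\rangle>\mathbb F(Y)-\mathbb F(X)+\delta d^2\Big)\to0 .$$

*If $n=0$, this probability is at most $Ce^{-cd^2}$. The constants depend on $X,Y$ only through their admissibility constants.*

In this section $n=0$. We add weak observations of every layer. For positive semidefinite matrices $S^l$ acting on the neuron index, set

$$X_S=\Big(\sqrt s\,d\,\Phi,\ \big(\sqrt d\,(S^l)^{1/2}z^l\big)_{l\le L}\Big).$$

Write $|N|_p$ for the entrywise $\ell_p$ norm of a matrix.

**Lemma 11.** *For every $\eta>0$ there is a choice of $S$ with $\|S^l\|_{\rm op}\le C\eta$, where $C$ does not depend on $\eta$, such that a posterior sample given $X_S+Z$ satisfies $\mathbb E|B^l-\mathbb EB^l|_3^3=o(d)$ for every $l$.*

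Fix this $S$. The added signals have energy $O(\eta d^2)$, so

$$I(\sqrt s\,d\,\Phi)\ge I(X_S)-C\eta d^2.\tag{4}$$

Define deterministic matrices by

$$\hat K^0=I,\qquad\hat B^l=\mathbb E\big[W^l\hat K^{l-1}(W'^l)^\top\big]/k_{l-1},\qquad\hat K^l=g[\hat B^l].$$

Let $(e_i,\lambda_i^{l-1})$ and $(v_j,\beta^l_j)$ be orthonormal eigensystems of $\hat K^{l-1}$ and $\hat B^l$. Then

$$\beta^l_j=\frac1{k_{l-1}}\sum_iq^l_{ji}\lambda^{l-1}_i,\qquad q^l_{ji}:=\mathbb E\big(\mathbb E[v_j^\top W^le_i\mid X_S+Z]\big)^2\in[0,1].\tag{5}$$

Hadamard products preserve positive semidefiniteness and are submultiplicative in operator norm. By induction, all these eigenvalues therefore lie in $[0,1]$.

We claim that $\mathbb E|K^l-\hat K^l|_1=o(d)$. Suppose this holds for $l-1$. The entries are bounded, so $\mathbb E|K^{l-1}-\hat K^{l-1}|_2^2=o(d)$. By (3), and since $\Pr(\bar\theta\ne\theta)\le Ce^{-c\sqrt d}$, we get $|\mathbb EB^l-\hat B^l|_2^2=o(d)$. Lemma 11 now gives $\mathbb E|B^l-\hat B^l|_3^3=o(d)$.

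Since $g$ vanishes to third order, $|g(t)-g(t')|\le C|t-t'|(t^2+t'^2)$ on bounded sets. Also $|B^l|_3^3+|\hat B^l|_3^3=O(d)$. Hölder's inequality proves the claim for $l$. In particular,

$$\mathbb E\langle\Phi,\Phi'\rangle=a^\top\hat K^La/k_L+o(1).\tag{6}$$

### 4.2 Step II: The Information Cost of an Overlap

Let $\Gamma$ act on $\theta$, with the matrices $v_je_i^\top$ of all layers as eigenvectors and arbitrary eigenvalues $t^l_{ji}\ge0$. Lemma 5(a) with $X=\Gamma^{1/2}\theta$ and $Y=X_S$, followed by Lemma 5(b), gives

$$I(X_S)\ge\tfrac12\mathrm m(X_S|X_S)+\sum_{l,j,i}\Big(i(t^l_{ji})-\tfrac12t^l_{ji}(1-q^l_{ji})\Big).$$

Optimize each $t^l_{ji}$, keep only the $\Phi$ part of the first term, and use (6):

$$\frac{I(X_S)}{d^2}\ge\frac s2-\frac s2\cdot\frac{a^\top\hat K^La}{k_L}+\sum_lw_l\,\underset{j,i}{\mathrm{avg}}\;r(q^l_{ji})-o(1).\tag{7}$$

### 4.3 Step III: Reduction to a Profile

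Define convex non-decreasing functions on $[0,1]$ by

$$\Psi_{L-1}(t)=\underset j{\mathrm{avg}}\ \sup_{q\in[0,1]}\Big\{\frac s2a_j^2g(qt)-w_Lr(q)\Big\},\qquad\Psi_{l-1}(t)=\sup_{q\in[0,1]}\big\{\Psi_l(g(qt))-w_lr(q)\big\}.$$

The $j$th summand of $\Psi_{L-1}$ is Lipschitz in $a_j^2$, uniformly in $t$. Hence $s/2-\Psi_0(1)\to\mathcal I(0,s)$.

We start with the last layer. For $B\succeq0$ and $p\ge2$,

$$\sum_{j,j'}a_ja_{j'}(B_{jj'})^p\le\sum_ja_j^2\sum_{j'}|B_{jj'}|^p\le\sum_ja_j^2\big((B^2)_{jj}\big)^{p/2}\le\sum_ja_j^2(B^p)_{jj}.$$

Order the $\beta^L_j$ in the same way as the $a_j^2$. Von Neumann's trace inequality then gives $a^\top\hat K^La\le\sum_ja_j^2g(\beta^L_j)$. By (5) and Jensen's inequality,

$$\frac s2\cdot\frac{a^\top\hat K^La}{k_L}\le\underset{j,i}{\mathrm{avg}}\ \frac s2a_j^2g(q^L_{ji}\lambda_i^{L-1})\le\underset i{\mathrm{avg}}\ \Psi_{L-1}(\lambda_i^{L-1})+w_L\,\underset{j,i}{\mathrm{avg}}\ r(q^L_{ji}).\tag{8}$$

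For the inner layers we use [12, Section 5.5]: the singular values of a Hadamard product are weakly majorized by the products of the ordered singular values. Iterating this and applying Ky Fan's inequality shows that $(\lambda^l_j)_j$ is weakly majorized by $(g(\beta^l_j))_j$. Both $\Psi_l$ and $\Psi_l\circ g$ are convex and non-decreasing, so

$$\underset j{\mathrm{avg}}\ \Psi_l(\lambda^l_j)\le\underset j{\mathrm{avg}}\ \Psi_l(g(\beta^l_j))\le\underset{j,i}{\mathrm{avg}}\ \Psi_l\big(g(q^l_{ji}\lambda^{l-1}_i)\big)\le\underset i{\mathrm{avg}}\ \Psi_{l-1}(\lambda_i^{l-1})+w_l\,\underset{j,i}{\mathrm{avg}}\ r(q^l_{ji}).\tag{9}$$

Chain (8) and (9) down to $\lambda^0_i=1$. The rate terms cancel those in (7), leaving $I(X_S)/d^2\ge s/2-\Psi_0(1)-o(1)$. Using (4) and letting $\eta\to0$ proves the lower bound in Proposition 9.

## 5 Proof of Upper Bound

We apply Lemma 5(a) with the two channels exchanged. By truncation and approximation in $L^1(\nu)$, the infimum defining $\mathcal I(0,s)$ may be restricted to profiles bounded away from $1$ with $q_L$ continuous. Fix such a profile, and put $q_{L,j}=q_L(a_j)$.

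Choose $t_{l,j}\ge0$ with $2i'(t_{l,j})=1-q_{l,j}$, and let $Y=(\sqrt{t_{l,j}}\,W^l_{ji})_{l,j,i}$. Since $i$ is concave, $t_{l,j}$ attains the supremum defining $r(q_{l,j})$. Thus

$$I(Y)-\tfrac12\mathrm m(Y|Y)=\sum_{l,j,i}r(q_{l,j})=d^2R(q)+o(d^2).$$

A posterior sample given $Y+Z$ satisfies the hypothesis of Lemma 6, so $\mathrm m(\Phi|Y)\to1-Q(q)$.

**Proof** (of Proposition 9). Lemma 5(a) gives $\limsup I(\sqrt s\,d\,\Phi)/d^2\le R(q)+\frac s2(1-Q(q))$. Take the infimum over $q$ and combine with Section 4. ∎

## 6 From the Code to the Samples

Let $T_s=\sqrt s\,d\,\Phi+Z$ and $I_n(s)=I(\bar\theta;\tilde D_n,T_s)$. This quantity is concave in $s$, with slope $\frac{d^2}2(\mathbb E\|\Phi\|^2-\mathbb E\langle\Phi,\Phi'\rangle)$. Its increments in $n$ are bounded. They are also non-increasing, since the samples are i.i.d. given $\bar\theta$.

Along a subsequence, $I_{\lfloor td^2\rfloor}(s)/d^2$ therefore converges locally uniformly to a function $f(t,s)$. It is concave in $s$ with slopes in $[0,\frac12]$, and $f(0,s)=\mathcal I(0,s)$ by Proposition 9. The next lemma says that a new sample achieves capacity.

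**Lemma 12.** *Suppose that $s>0$ and that $v=\partial_sf(t,s)$ exists. For $n=\lfloor td^2\rfloor$, along the subsequence,*

$$I_{n+1}(s)-I_n(s)\to\mathsf C(2v).$$

*Consequently, $f(t',s)\le f(t,s)+(t'-t)\mathsf C(2v)$ for all $t'\ge0$.*

**Proof.** By concavity in $s$, $\mathbb E\langle\Phi,\Phi'\rangle\to Q:=1-2v$. Apply Lemma 10 with $X=\sqrt s\,d\,\Phi$ and $Y=\sqrt{s'}\,d\,\Phi$, where $s'>s$. With probability tending to one,

$$(\sqrt{ss'}-s)\langle\Phi,\Phi'\rangle\le\tfrac12(s'-s)-f(t,s')+f(t,s)+o(1).$$

Letting $s'\downarrow s$ gives $\Pr(\langle\Phi,\Phi'\rangle>Q+\delta)\to0$ for every $\delta>0$. The overlap is bounded and its mean tends to $Q$, so it converges to $Q$ in probability.

Let $\pi$ be the conditional law of $\tilde F_{\bar\theta}(x)$ given $(\tilde D_n,T_s,x)$. By Lemma 7(a), any fixed number of conditionally independent draws from $\pi$ converge jointly to standard Gaussians with pairwise correlation $Q$. Convergence of exchangeable sequences implies convergence of their directing measures [1, Section 7]. Hence the random measure $\pi$ converges in law to $\mathcal N(\sqrt Q\,Z,1-Q)$.

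The increment $I_{n+1}-I_n$ is the expected information across the AWGN channel with input law $\pi$. Mutual information is weakly lower semicontinuous, so the liminf of the increment is at least $\mathsf C(1-Q)$. The capacity bound shows that it is at most $\mathsf C(\mathbb E\,\mathrm{Var}\,\pi)\to\mathsf C(1-Q)$. The last claim follows from concavity in $n$. ∎

**Lemma 13.** *We have $f(\alpha,s)=\mathcal I(\alpha,s)$ for all $\alpha,s\ge0$. In particular, the full sequence converges.*

**Proof.** Let $\kappa(b)=\frac12(b\Delta-1-\log(b\Delta))\ge0$. Then $\min_{b>0}\{vb+\kappa(b)\}=\mathsf C(2v)$, attained at $b=1/(\Delta+2v)$. Fix $\eta>0$. For $t\in[0,\alpha]$, put $\tau=\alpha+\eta-t$ and

$$V(t)=\min_{y>s}\big\{f(t,y)+\tau\kappa\big((y-s)/\tau\big)\big\}.$$

At a minimizer $y$, the concave function $f(t,\cdot)$ is touched from below by a smooth function. It is therefore differentiable there, and its slope $v$ satisfies $(y-s)/\tau=1/(\Delta+2v)$.

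As a function of $\tau$, the penalty term has derivative $\mathsf C(2v)$ at this point and second derivative $1/(2\tau)$. Using the same $y$ at another time $t'\in[0,\alpha]$, and applying Lemma 12, we get

$$V(t')\le V(t)+(t'-t)^2/(4\eta).$$

This holds for all $t,t'$, so $V$ is constant. Exchanging the infima over $y$ and $q$ gives $V(0)=\mathcal I(\alpha+\eta,s)$. Also $0\le V(\alpha)-f(\alpha,s)\le\eta/(2\Delta)$. Let $\eta\to0$. ∎

**Proof** (of Theorem 1). Return to the general model, and build $\tilde F$ and $T_s$ from its truncation at level $M$. Apply Lemma 5(c) conditionally on the inputs. With Lemmas 8 and 13 it yields, for each $s\ge0$,

$$\lim_{M\to\infty}\limsup_{d\to\infty}\big|d^{-2}I(\theta,\bar\theta;D_n,T_s)-\mathcal I(\alpha,s)\big|=0.\tag{10}$$

The case $s=0$ is the first claim.

Now suppose that $\mathcal I'(\alpha)$ exists. By the capacity bound, each sample after the $n$th adds at most $\mathsf C(\varepsilon_n)$ to the information. Hence $\liminf\mathsf C(\varepsilon_n)\ge\mathcal I'(\alpha)$.

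For the reverse bound, fix small $\delta,s>0$ and let $n'=\lfloor(\alpha-\delta)d^2\rfloor$. The observation $T_s$ carries at most $(s/2+o(1))d^2$ nats. By the chain rule, some $m\in[n',n)$ has

$$I(T_s;y_{m+1}\mid D_m,x_{m+1})\le s/\delta .$$

The labels have bounded fourth moments (Appendix B.3). By Pinsker's and Hölder's inequalities, revealing $T_s$ changes the conditional mean of $y_{m+1}$ by at most $C\sqrt{s/\delta}$ in mean square. Writing $\varepsilon'$ for the Bayes error given $(D_{n'},T_s)$, we conclude that

$$\varepsilon_n\le\varepsilon_m\le\varepsilon'+C\sqrt{s/\delta}.$$

For a posterior sample given $(D_{n'},T_s)$, we have $\varepsilon'=\frac12\mathbb E(F_\theta(x)-F_{\theta'}(x))^2$. Lemmas 7(a) and 8, followed by the I-MMSE relation, give

$$\varepsilon'\le\tfrac12\mathbb E\|\Phi-\Phi'\|^2+C\omega_M+o(1)\le\frac2{sd^2}I(\theta,\bar\theta;T_s\mid D_{n'})+C\omega_M+o(1).$$

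Let $d\to\infty$ and then $M\to\infty$, using (10). If $Q_\delta$ is a limit of overlaps along a minimizing sequence at $\alpha-\delta$, then

$$\limsup\varepsilon_n\le\frac2s\big(\mathcal I(\alpha-\delta,s)-\mathcal I(\alpha-\delta,0)\big)+C\sqrt{s/\delta}\le1-Q_\delta+C\sqrt{s/\delta}.$$

Finally let $s\to0$ and then $\delta\to0$. The supergradients $\mathsf C(1-Q_\delta)$ converge to $\mathcal I'(\alpha)$, which completes the proof. ∎

Theorems 2 and 3 follow by analyzing (2). Their proofs are in Appendix D.

## Appendix A. Proof of Lemma 5

(a) Apply Proposition 4 to $V=(X,Y)$. The function $J$ lies below its tangent plane at $\mathrm{diag}(0,I)$. Evaluate this inequality at $\mathrm{diag}(I,0)$.

(b) We adapt the I-MMSE proof of the entropy power inequality [24]. Let $\Gamma_t$ have the eigenvectors of $\Gamma$ and the eigenvalues $\min(\lambda_m,t)$. Let $\Pi_t$ project onto the eigenvectors with $\lambda_m>t$. Since $\Gamma_t\preceq tI$, we have $M(\Gamma_t)\succeq M(tI)=2i'(t)I$. Hence, for almost every $t$,

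$$\frac d{dt}J(\Gamma_t)=\tfrac12\operatorname{tr}\big(\Pi_tM(\Gamma_t)\big)\ge\operatorname{rank}(\Pi_t)\,i'(t).$$

Integrate over $t\ge0$.

(c) This is a form of the Wasserstein continuity of entropy [20]. Put $X_t=(1-t)X+tY$. The score of $X_t+Z$ at $y$ is $\mathbb E[X_t\mid X_t+Z=y]-y$. Differentiating the entropy gives

$$\frac d{dt}I(X_t)=\mathbb E\big\langle X_t-\mathbb E[X_t\mid X_t+Z],\,Y-X\big\rangle .$$

Apply Cauchy–Schwarz and integrate. ∎

## Appendix B. Proofs from Section 3

### B.1 Proof of Lemma 6

The operator norm bound for matrices with bounded independent centered entries is standard, and fails with probability at most $Ce^{-cd}$. When it holds, (3) and the inequality $\|g[B]\|_{\rm op}\le g(\|B\|_{\rm op})$ bound the operator norms of all $B^l$ and $K^l$. This includes the Gram matrices, for which $\theta'=\theta$.

Condition on the layers below $l$, assuming that they satisfy the norm bound. The quantities $\|z^l_j\pm z'^l_{j'}\|$ are convex and $Cd^{-1/2}$-Lipschitz in the independent bounded pairs $(W^l_{ji},W'^l_{j'i})_i$. By Talagrand's convex distance inequality [6] and polarization, $B^l_{jj'}$ is within $d^{-1/4}$ of its conditional mean, except with probability $Ce^{-c\sqrt d}$. That mean is $\mathbf 1_{j=j'}\,q_{l,j}\operatorname{tr}K^{l-1}/k_{l-1}$. A union bound and induction give the estimate for $B^l$.

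The off-diagonal terms contribute at most $Cd^{-1}|B^L|_2^2\max_{j\ne j'}|B^L_{jj'}|=O(d^{-1/4})$ to $\langle\Phi,\Phi'\rangle$. ∎

### B.2 Proof of Lemma 7

**Trees and Wick polynomials.** The space $\mathcal H_l$ is a direct sum indexed by ordered rooted trees $\tau$. All leaves of $\tau$ are at depth $l$, and each internal vertex $v$ has $p_v\in[3,M]$ children. The $\tau$ summand has one factor $\mathbb R^d$, called a *leg*, for each leaf.

For a tensor $X$ with $m$ legs, let $\mathsf W(X)=\langle X,\mathrm{He}_m(x)\rangle$, where $\mathrm{He}_m(x)$ is the Hermite tensor. We use three standard facts [13].

- $\mathbb E\,\mathsf W(X)\mathsf W(Y)$ is the sum of $\langle X,\pi Y\rangle$ over all bijections $\pi$ between the legs.
- $\mathsf W(X)\mathsf W(Y)$ is the sum, over partial matchings between the legs of $X$ and those of $Y$, of $\mathsf W$ applied to the corresponding contraction. The empty matching defines the Wick product $\diamond$.
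- All $L^p$ norms with $p<\infty$ are equivalent on polynomials of bounded degree.

Put $N_\tau=\prod_vp_v!$, and define

$$\mathcal WU=\sum_\tau N_\tau^{-1/2}\,\mathsf W(U_\tau),\qquad\tilde F_\theta=\mathcal W\Phi(\theta).$$

The linear map $\mathcal W:\mathcal H_l\to L^2$ is bounded uniformly in $d$, and

$$\mathcal Wh^l_j=\sum_p\mu_p(\mathcal Wz^l_j)^{\diamond p}/\sqrt{p!}.\tag{11}$$

**Flattenings.** For a set $S$ of legs, let $\|X\|_S$ be the operator norm of $X$ viewed as a matrix between $S$ and its complement. This norm is multiplicative under tensor products. Say that $S$ *splits* a tensor if it contains some but not all of its legs.

Suppose the tensors $Y_j$ are not split and their Gram matrix has operator norm $O(1)$. Then

$$\Big\|\sum_jb_jX_j\otimes Y_j\Big\|_S\le C\Big(\sum_jb_j^2\|X_j\|_S^2\Big)^{1/2}.\tag{12}$$

To see this, write the $Y_j$ as the images of orthonormal vectors under a bounded operator. Then apply the matrix to a unit vector on the side opposite to the $Y_j$.

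Fix $\theta\in\mathcal G$, and let $U=\sum_jb_jh^l_j$ with $\max_j|b_j|=O(d^{-1/2})$. Both $\Phi$ and the vectors $z^{l+1}_m$ have this form. If the root of $\tau$ has subtrees $\tau_1,\dots,\tau_p$, then

$$U_\tau=\mu_p\sum_jb_j\,(z^l_j)_{\tau_1}\otimes\dots\otimes(z^l_j)_{\tau_p}.\tag{13}$$

Any nonempty product of these factors has a bounded Gram matrix in $j$. We prove two estimates by induction on the height.

*(i) If $S$ splits $U_\tau$, then $\|U_\tau\|_S\le Cd^{-1/2}$.*

If no factor in (13) is split, the flattening is $\mathrm{diag}(b)$ between two bounded operators. If some factors are split and some are not, use (12) and the induction hypothesis. If all $p\ge3$ factors are split, the triangle inequality gives $C\sqrt d\cdot d^{-3/2}$.

*(ii) If $S$ consists of the leaves below two vertices of equal height with different parents, then $\|U_\tau\|_S\le C/d$.*

Since $p\ge3$, some factor in (13) contains neither vertex. Take it as $Y_j$ in (12). If both vertices lie in one subtree, that factor contributes $C/d$ by induction. Otherwise two factors are split, and each contributes $Cd^{-1/2}$ by (i).

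**Covariances.** Let $U'$ have the same form and height as $U$, with weights $\theta'\in\mathcal G$. Consider a bijection $\pi$ between the leaves of $\tau$ and $\tau'$ that is not induced by an isomorphism of rooted trees.

Each height partitions the leaves according to their ancestors at that height. Take the lowest height at which the partitions of $\tau$ and $\tau'$ differ. One level below it there are two common blocks that share a parent in one tree, say $\tau$, but not in the other. Let $S$ be their union.

The flattening of $U_\tau$ along $S$ has rank $O(d)$, because its $S$ part is determined by the neuron index of the shared parent. Its nuclear norm is therefore $O(\sqrt d)$. By (ii), the flattening of $U'_{\tau'}$ has operator norm $O(1/d)$. Hence $|\langle U_\tau,\pi U'_{\tau'}\rangle|\le Cd^{-1/2}$.

For fixed $\tau$, exactly $N_\tau$ pairs $(\tau',\pi)$ are isomorphisms, one for each reordering of the children at every vertex. Each has $N_{\tau'}=N_\tau$ and $\pi U'_{\tau'}=U'_\tau$. Therefore

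$$\mathbb E_x[\mathcal WU\cdot\mathcal WU']=\langle U,U'\rangle+O(d^{-1/2}).\tag{14}$$

**Higher moments.** Let $G$ be a fixed linear combination of functions $\mathcal WU$, possibly with different weights in $\mathcal G$, and let $v=\mathbb EG^2$. Expand $G\cdot G^{\diamond p}$ by the product formula. Each term contracts a tensor $X$ with some $X_1\otimes\dots\otimes X_p$.

The empty matchings give $G^{\diamond(p+1)}$. Matching all of $X$ with all of one $X_i$ gives $pv\,G^{\diamond(p-1)}$. In every other term, one of the following happens:

- $X$ is partly matched;
- some $X_i$ is partly matched;
- $X$ is matched with at least two whole factors.

In each case the norm of the contraction is at most a constant times the operator norm of a split tensor, which is $O(d^{-1/2})$ by (i).

So the Wick powers obey the Hermite recursion up to $O(d^{-1/2})$. With $\mathrm{He}_p(\cdot\,;v)$ denoting the monic Hermite polynomials for variance $v$, we obtain

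$$G^{\diamond p}=\mathrm{He}_p(G;v)+O(d^{-1/2})\quad\text{in }L^2.\tag{15}$$

Since $\mathbb EG^{\diamond p}=0$ for $p\ge1$, the moments of $G$ are Gaussian up to $O(d^{-1/2})$. Polarization and (14) prove part (a).

**Lipschitz bounds.** We have $\|h^l_j-h'^l_j\|\le C\|z^l_j-z'^l_j\|$. With the operator norm bounds, induction gives

$$\sum_j\|z^l_j-z'^l_j\|^2\le C\|\theta-\theta'\|_F^2/d .$$

Telescope the tensor powers in $\Phi-\Phi'$, and apply (12) with $S$ empty and $X_j=z^L_j-z'^L_j$. This gives $\|\Phi-\Phi'\|\le C\|\theta-\theta'\|_F/d$, which proves part (b). ∎

### B.3 Proof of Lemma 8

**The forward pass.** In this paragraph, bounds hold in every $L^p$ over $(\theta,x)$, for both the original and the truncated network. By Rosenthal's inequality and induction, all coordinates in (1) have bounded moments.

Put $m_l=\|x^l\|^2/k_l$. The first three moments of $P$ are Gaussian. For $\varphi\in C^4$ with polynomially bounded derivatives, Lindeberg replacement therefore gives

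$$\mathbb E[\varphi(u^l_j)\mid x^{l-1}]=\mathbb E_Z\varphi(\sqrt{m_{l-1}}\,Z)+O(1/d).$$

Taking $\varphi=\sigma^2$ shows inductively that $m_l=1+O(d^{-1/2})$. Hence $u^l_j$ converges to $\mathcal N(0,1)$ with all moments.

The function $t\mapsto\mathbb E\sigma(\sqrt t\,Z)$ and its derivative vanish at $t=1$, because $\sigma$ has no Hermite components of degree $0$ or $2$. Taking $\varphi=\sigma$ thus gives

$$\mathbb E[x^L_j\mid x^{L-1}]=O(1/d).\tag{16}$$

In particular, $F_\theta(x)$ has bounded moments.

We also use the following bound. If $\xi_1,\dots,\xi_{k_L}$ are i.i.d. given $(x,W^{<L})$, then

$$\mathbb E\Big(k_L^{-1/2}\sum_ja_j\xi_j\Big)^2\le C\,\mathbb E\xi_1^2+Cd\,\mathbb E\big(\mathbb E[\xi_1\mid x,W^{<L}]\big)^2.\tag{17}$$

**Truncation.** Mark the truncated network by hats, and let $\delta_l=\limsup_d\|x^l_1-\hat x^l_1\|_{L^2}$. The square $|\sigma(u)-\sigma(\hat u)|^2$ is at most $|u-\hat u|$ times a fixed polynomial. Hence

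$$\delta_l\le C\big(\delta_{l-1}+\|W-\hat W\|_{L^2}\big)^{1/2}+\|\sigma(Z)-\hat\sigma(Z)\|_{L^2}.$$

Here $C$ does not depend on $M$, since the limiting moments of $u$ and $\hat u$ are Gaussian. So $\delta_L\to0$ as $M\to\infty$. By (16) and (17), $\limsup_d\|F-\hat F\|_{L^2}\le C\delta_L$.

**Passing to Wick powers.** Fix $M$, drop the hats, and evaluate $z,h$ at the i.i.d. weights. All quantities have polynomially bounded moments, so the event $\theta\notin\mathcal G$ is negligible.

Let $\xi^l_j=x^l_j-\mathcal Wh^l_j$, so that $\xi^0=0$. The weights are centered and independent, which gives $\|u^l_j-\mathcal Wz^l_j\|_{L^2}=\|\xi_1^{l-1}\|_{L^2}$. On $\mathcal G$, equations (11), (14) and (15) give $\mathcal Wh^l_j=\sigma(\mathcal Wz^l_j)+o(1)$ in $L^2$. Higher moments are bounded, so induction yields $\|\xi^l_1\|_{L^2}\to0$.

For the conditional mean, boundedness of $\mathcal W$ gives

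$$\mathbb E\big(\mathcal W\,\mathbb E[h^L_1\mid W^{<L}]\big)^2\le C\,\mathbb Eg(\langle z^L_1,z^L_2\rangle)=O(d^{-5/4}).$$

Here we used $\mathbb E\langle z^L_1,z^L_2\rangle^2=O(1/d)$, together with $|\langle z^L_1,z^L_2\rangle|\le Cd^{-1/4}$ on $\mathcal G$. Now (16) and (17) show that the truncated network is within $o(1)$ of $\tilde F_{\bar\theta}$ in $L^2$.

**The variational formula.** The truncated kernels converge to $g$ uniformly on $[0,1]$. For $q\le1-\delta$, the supremum defining $r$ may be restricted to $\lambda\le1/\delta$, since $2i'(\lambda)\le1/(1+\lambda)$. By Lemma 5(c), the truncated rate functions converge to $r$ uniformly on $[0,1-\delta]$.

Capping a profile at $1-\delta$ does not increase $R$. It changes $Q$ by an amount that tends to zero with $\delta$, uniformly in $M$. Hence the infima converge. ∎

## Appendix C. Proofs from Section 4

### C.1 Proof of Lemma 10

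Let $\bar\pi$ be the law of $\bar\theta$, and let $T=X(\bar\theta)+Z$. With respect to a fixed reference measure, the observations have density

$$p_X(\tilde D_n,T)=\int\exp\Big(-\sum_m\frac{(y_m-\tilde F_\vartheta(x_m))^2}{2\Delta}+\langle T,X(\vartheta)\rangle-\tfrac12\|X(\vartheta)\|^2\Big)\,d\bar\pi(\vartheta).$$

Put $\ell_X=\log p_X(\tilde D_n,T)$. Then $\mathbb E\ell_X=\mathbb F(X)-n/2$. We first show that $\ell_X$ concentrates at scale $d^2$.

**Fluctuations given $\bar\theta$.** The function $\ell_X$ is $Cd$-Lipschitz in $T$. For $n=0$, Gaussian concentration bounds the probability of a deviation $\delta d^2$ by $2e^{-cd^2}$.

For $n>0$, let $\langle\cdot\rangle_{-m}$ be the posterior average without sample $m$. By Jensen's inequality, removing that sample changes $\ell_X$ by at most $\langle(y_m-\tilde F_\vartheta(x_m))^2\rangle_{-m}/(2\Delta)$. This has a bounded second moment, so the Efron–Stein inequality gives $\mathrm{Var}(\ell_X\mid\bar\theta)=O(d^2)$.

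**Dependence on $\bar\theta$.** Let $\phi(\bar\theta)=\mathbb E[\ell_X\mid\bar\theta]$. The derivative of $\ell_X$ in $y_m$ has absolute value at most $\langle|y_m-\tilde F_\vartheta(x_m)|\rangle_{-m}/\Delta$, because the likelihood of sample $m$ decreases with this distance. Change the teacher in one sample at a time, and then in $T$. By Lemma 7,

$$|\phi(\theta^1)-\phi(\theta^2)|\le Cn\|\tilde F_{\theta^1}-\tilde F_{\theta^2}\|_{L^2}+Cd\|\theta^1-\theta^2\|_F\le Cd\|\theta^1-\theta^2\|_F+o(d^2).$$

Consider the subsets of $\mathcal G$ on which $\phi$ is at most, or at least, its median. Each has prior probability at least $1/3$. By McDiarmid's inequality, $\bar\theta$ is within Hamming distance $\epsilon d^2$ of both, except with probability $Ce^{-c\epsilon^2d^2}$.

The weights are bounded, so the corresponding Frobenius distances are $O(\sqrt\epsilon\,d)$. Since $\phi$ has oscillation $O(d^2)$, its mean and median differ by $o(d^2)$. Thus $\Pr(|\ell_X-\mathbb E\ell_X|>\delta d^2)\to0$, with the bound $Ce^{-cd^2}$ when $n=0$. The same holds for $Y$.

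**Changing the signal.** Let $T'=Y(\bar\theta)+Z$, with the same noise, and let $u=\delta d^2/4$. The posterior average of $\exp\langle X(\vartheta),T'-T\rangle$ equals $p_X(\tilde D_n,T')/p_X(\tilde D_n,T)$.

The pair $(\tilde D_n,T')$ has density $p_Y$. By Markov's inequality, $p_X(\tilde D_n,T')\le e^up_Y(\tilde D_n,T')$ except with probability $e^{-u}$. If in addition $\ell_X$ and $\ell_Y$ are within $u$ of their means, the posterior average is at most $\exp(\mathbb F(Y)-\mathbb F(X)+3u)$. Markov's inequality under the posterior completes the proof. ∎

### C.2 Proof of Lemma 11

**Choice of $S$.** By Proposition 4, the gradient of $I(X_S)$ in $S^l$ is $\frac d2M^l$, where

$$M^l=\mathbb E\,\mathrm{Gram}(z^l)-\mathbb EB^l,\qquad 0\preceq M^l\preceq C_0I .$$

Choose $S$ to minimize

$$I(X_S)+\frac d{4\eta}\sum_l\|S^l-2C_0\eta I\|_F^2$$

over positive semidefinite matrices. If $S^lv=0$ for a unit vector $v$, the derivative in the direction $vv^\top$ is negative. So the minimizer is interior. It satisfies $S^l=\eta(2C_0I-M^l)$, and its eigenvalues lie in $[C_0\eta,2C_0\eta]$.

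Let $S'$ be obtained by replacing one $S^l$ with $S^l+A\succeq0$. Minimality gives

$$\mathbb F(X_{S'})-\mathbb F(X_S)\le\frac d2\langle A,\mathbb EB^l\rangle+\frac d{4\eta}\|A\|_F^2.\tag{18}$$

**Concentration along matchings.** Let $\mathcal E$ be the set of $k_l\times k_l$ matrices with entries in $\{0,\pm1\}$ and at most one nonzero entry in each row and column. Then $|\mathcal E|\le(2k_l+1)^{k_l}=e^{o(d^2)}$.

For $E\in\mathcal E$ and $t\in(0,1)$, obtain $Y$ from $X_S$ by replacing $(S^l)^{1/2}$ with $(S^l)^{1/2}+t(S^l)^{-1/2}E^\top$. Both maps are admissible by Lemma 7(b), uniformly in $E$. This replacement corresponds to $A=t(E+E^\top)+t^2E(S^l)^{-1}E^\top$. The matrix $\mathbb EB^l$ is symmetric, so (18) gives

$$\mathbb F(Y)-\mathbb F(X_S)\le td\,\langle E,\mathbb EB^l\rangle+C_\eta t^2d^2 .$$

On the other hand,

$$\langle X_S(\bar\theta'),Y(\bar\theta)-X_S(\bar\theta)\rangle=td\,\langle E,B^l\rangle .$$

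Put $N=B^l-\mathbb EB^l$. Lemma 10 with $\delta=t^2$ and a union bound show that $\max_{E\in\mathcal E}\langle E,N\rangle\le(C_\eta+1)td$ with probability tending to one. This maximum always lies in $[0,Cd]$, and $t$ is arbitrary. Its expectation is therefore $o(d)$.

**From matchings to entries.** Since $\|N\|_{\rm op}\le C$, each row and column of $N$ has at most $C/\delta^2$ entries exceeding $\delta$ in absolute value. By König's edge-coloring theorem, these entries split into $O(\delta^{-2})$ matchings. Hence

$$|N|_3^3\le\delta\,|N|_2^2+C\delta^{-2}\max_{E\in\mathcal E}\langle E,N\rangle .$$

Take expectations, use $|N|_2^2=O(d)$, and let $d\to\infty$ and then $\delta\to0$. ∎

## Appendix D. Proofs of Theorems 2 and 3

Write $G(Q)=\mathsf C(1)-\mathsf C(1-Q)$, so that

$$\mathcal I(\alpha)=\alpha\mathsf C(1)+\inf_q\{R(q)-\alpha G(Q(q))\}.$$

By convexity, $G(Q)\le\mathsf C(1)Q$.

The identity $2i''(\lambda)=-\mathbb E\,\mathrm{Var}(W\mid\sqrt\lambda W+Z)^2$ from [19] gives $i(\lambda)\ge\lambda/2-\lambda^2\mathbb EW^4/4$. Hence $r(q)\ge q^2/(4\mathbb EW^4)$. Since $g(t)\le t^3$ on $[0,1]$ and $L\ge2$, we have $Q\le q_1^9$. Every profile therefore satisfies

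$$R\ge c\,Q^{2/9},\tag{19}$$

with $c$ independent of $L$.

**Proof** (of Theorem 2). Inequality (19) gives $\alpha_c>0$, and the constant profile $1/2$ gives $\alpha_c<\infty$. For $\alpha\le\alpha_c$ we have $\mathcal I(\alpha)=\alpha\mathsf C(1)$, so part 1 follows from Theorem 1.

For $\alpha\in(\alpha_c,2\alpha_c)$, nearly optimal profiles satisfy

$$cQ^{2/9}\le R<\alpha G(Q)\le2\alpha_c\mathsf C(1)Q .$$

This forces $Q\ge Q_0$ for a constant $Q_0>0$. Apply Theorem 1 at points of differentiability in this interval, and use that $\varepsilon_n$ is non-increasing in $n$. ∎

**Proof** (of Theorem 3). Let $\chi=g'(1)=\mathbb E\sigma'(Z)^2\ge3$. We establish three facts as $L\to\infty$.

*(i) Some profile has $Q\to1$ and $R\le(1+o(1))\mathsf R_L$.*

For finitely supported $P$, take all $q_l=1$. For Gaussian $P$, take $1-q_l=L^{-2}\chi^{-(L-l+1)}$. The inequality $1-g(q\rho)\le\chi(2-q-\rho)$ gives $1-Q\le1/L$, while $R\le\frac{L^2}4\log\chi+O(L\log L)$.

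*(ii) If $Q\ge L^{-5}$, then $R\ge(1-o(1))\mathsf R_L$.*

Let $g^{(m)}$ denote the $m$th iterate of $g$, so that $Q\le g^{(L-l+1)}(q_l)$. Fix a small $\delta>0$ and put $m_0=\lceil\log L\rceil$. For large $L$,

$$g^{(m_0)}(1-\delta)\le(1-\delta)^{3^{m_0}}<L^{-5}.$$

So for $l\le L-m_0$, the number $q_l$ and its first $L-l+1-m_0$ iterates all exceed $1-\delta$.

For finitely supported $P$, this gives $R\ge(L-m_0)\,r(1-\delta)$, and $r(1-\delta)\to H(P)$ as $\delta\to0$.

For Gaussian $P$, put $\chi_\delta=g'(1-\delta)$. On $[1-\delta,1]$ we have $1-g(t)\ge\chi_\delta(1-t)$, so $1-q_l\le\chi_\delta^{-(L-l+1-m_0)}$. Summing the values $r(q_l)$ gives $R\ge(1-o(1))\frac{L^2}4\log\chi_\delta$. Let $\delta\to0$.

*(iii) If $0<Q<L^{-5}$, then $R/Q\ge cL^{35/9}\gg\mathsf R_L$.* This follows from (19).

Since $G(Q)\le\mathsf C(1)Q$, facts (ii) and (iii) give $\alpha_c\ge(1-o(1))\mathsf R_L/\mathsf C(1)$. Fact (i) gives the reverse inequality.

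Now let $\alpha=\beta'\mathsf R_L/\mathsf C(1)$ with $\beta'\in[\frac{1+\beta}2,\beta]$. By (i), nearly optimal profiles satisfy

$$R-\alpha G(Q)\le(1-\beta'+o(1))\mathsf R_L<0 .$$

By (iii) they have $Q\ge L^{-5}$. Then (ii) forces $G(Q)\to\mathsf C(1)$, that is, $Q\to1$, uniformly in $\beta'$. Choose $\beta'$ so that $\mathcal I$ is differentiable at $\alpha$. Theorem 1 and the monotonicity of $\varepsilon_n$ complete the proof. ∎
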